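\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Parametrizations of moduli spaces of curves]{Unirational parametrizations and the diagonal of the moduli space of curves of genus $11$}
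\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10; Secondary 14C25, 14E08, 14J28, 14M20}

\begin{document}

\begin{abstract}
The moduli space $\cM_g$ of complex curves of genus $g$ is known to be unirational for $g\le14$ and stably rational for $g\le10$. We prove that $\cM_{11}$ has unirational parametrizations of every sufficiently large degree, and that its smooth projective models have an integral decomposition of the diagonal. We also prove that $\cM_{14}$ has a unirational parametrization of odd degree.
\end{abstract}

\maketitle

\section{Introduction and notation}

Let $\cM_g$ be the coarse moduli space of smooth complex curves of genus $g$. It is a classical problem to decide how close $\cM_g$ is to being rational when $g$ is small.

For $g\le6$ the space $\cM_g$ is rational, by work of Igusa, Katsylo and Shepherd-Barron. We refer for this to the paper \cite{BBC} of B\"ohning, Graf von Bothmer and Casnati, who proved that the tetragonal divisor in $\cM_7$ is rational and proposed this as evidence for the rationality of $\cM_7$. R\'ios Ortiz \cite{RO} has recently shown that $\cM_g$ is stably rational for $g\le10$.

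For $11\le g\le14$ the space $\cM_g$ is unirational (see \cite{Se}, \cite{CR}, \cite{Ve}). In this range one parametrizes curves together with a special linear series, and the varieties of such series are far from rational. To our knowledge, the literature does not decide for any of these genera whether the known obstructions to stable rationality vanish.

The main obstruction is the following one (see \cite{Vo}). A smooth projective variety $X$ has an \emph{integral decomposition of the diagonal} if $\Delta_X$ is rationally equivalent to $X\times\{x\}+Z$, where $x\in X$ and no component of $Z$ dominates the first factor. Stably rational varieties have this property. It implies the vanishing of the unramified cohomology groups $H^i_{nr}(X,\bQ/\bZ)$ for all $i>0$.

A \emph{unirational parametrization of degree $d$} of $X$ is a dominant rational map $\bP^{\dim X}\dashrightarrow X$ of degree $d$. The existence of parametrizations of coprime degrees implies a decomposition of the diagonal (see \cite{YYZ} for a discussion). Our main result establishes these properties in the first open genus.

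\begin{theorem}\label{main}
Let $X$ be a smooth projective variety birational to $\cM_{11}$. Then:
\begin{enumerate}
\item $X$ has an integral decomposition of the diagonal;
\item $X$ has a unirational parametrization of every sufficiently large degree;
\item for $n<\dim X$, the group $\CH_n(X)$ is generated by classes of rational subvarieties.
\end{enumerate}
\end{theorem}

Thus the stable rationality of $\cM_{11}$ cannot be disproved by unramified cohomology, nor by any other invariant that is killed by a decomposition of the diagonal. In the largest genus of Verra's range we obtain the $2$--primary part of the statement.

\begin{theorem}\label{main14}
The space $\cM_{14}$ has a unirational parametrization of odd degree. In particular its unramified cohomology in positive degree has no $2$--torsion.
\end{theorem}

These results fall short of rationality. We do not prove that $\cM_{11}$ is stably rational, and parametrizations of coprime degrees do not imply stable rationality in general (see \cite[Theorem 1.6]{SA}). Nor do we settle the rationality of $\cM_7$.

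All three parts of Theorem \ref{main} are deduced from one fact: a rational variety dominates $\cM_{11}$ in such a way that the generic fibre has a zero--cycle of degree one. Section \ref{sIndex} collects the formal properties of such maps. In Section \ref{sModels} we embed a curve in $\bP^3$ by the series residual to a pencil, as is done in \cite{BBC} for genus $7$. Here the pencil is a $g^1_8$. Chang and Ran parametrized the resulting space curves by monads, and we show that the generic fibre of their parametrization has a point of odd degree.

In Section \ref{sDiagonal} we enlarge this parametrization by letting the curve move on the unique K3 surface containing it. The new generic fibre maps to a six--dimensional moduli space of sheaves on the surface, and this removes all the odd primes. In Section \ref{sParam} we turn the zero--cycle into actual parametrizations. Section \ref{s14} treats genus $14$.

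\subsection{Notation}
Varieties are irreducible, and they are defined over $\bC$ unless another field is named. The symbol $\approx$ stands for birational equivalence. We write $G(k,n)$ for the Grassmannian of $k$--dimensional subspaces of $\bC^n$, and $\CH_n$ for the Chow group of $n$--cycles.

Let $\varphi\colon V\dashrightarrow Y$ be a rational map from a variety of dimension $n$ to a projective variety. We denote by $[\varphi]\in\CH_n(Y)$ the push--forward of the fundamental class of a projective model of $V$ on which $\varphi$ is a morphism. It is zero if $\varphi$ is not generically finite onto its image.

\section{The index of a rational map}\label{sIndex}

The facts in this section are standard. Let $V$ be a smooth variety over a field $K$ of characteristic $0$. Its \emph{index} $\ind(V)$ is the greatest common divisor of the degrees of its closed points. It does not change if $V$ is replaced by a dense open subset (see \cite[Proposition 6.8]{GLL}). If $V$ is projective, then $\ind(V)$ divides the topological Euler characteristic, which is the degree of the top Chern class.

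For a prime $p$, let $K_p\subseteq\overline K$ be the fixed field of a Sylow pro--$p$ subgroup of the absolute Galois group. The Brauer group of $K_p$ is $p$--primary, and
$$
p\nmid\ind(V)\iff V(K_p)\ne\emptyset .
$$

The \emph{index} $\ind(f)$ of a dominant rational map $f\colon Y\dashrightarrow X$ is the index over $\bC(X)$ of its generic fibre, computed on any smooth dense open subset of $Y$ where $f$ is defined. It depends only on the extension of function fields.

\begin{lemma}\label{index}
Let $f\colon Y\to X$ be a surjective morphism of smooth projective varieties and put $i=\ind(f)$.
\begin{enumerate}
\item We have $f_*\CH_{\dim X}(Y)=i\bZ[X]$, and $i\CH_n(X)\subseteq f_*\CH_n(Y)$ for all $n$.
\item If $f'\colon Y'\dashrightarrow Y$ is dominant, then $\ind(f\circ f')$ divides $i\cdot\ind(f')$.
\item If $Y$ is rational, then $i\Delta_X$ is rationally equivalent to $i(X\times\{x\})+Z$, where no component of $Z$ dominates the first factor.
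\end{enumerate}
\end{lemma}

\begin{proof}
The first equality is obtained by taking closures of points of the generic fibre. If $f_*z=i[X]$, then $f_*(z\cdot f^*w)=iw$ for every $w\in\CH_n(X)$. This proves (1), and (2) follows.

For (3), put $K=\bC(X)$ and let $\xi\in X(K)$ be the point given by the diagonal. The generic fibre of $f$ is the fibre of $Y_K\to X_K$ over $\xi$, and it carries a zero--cycle of degree $i$. As $Y$ is rational, this cycle is equivalent on $Y_K$ to $iy$ with $y\in Y(\bC)$. Hence $i\xi=if(y)$ in $\CH_0(X_K)$. Spreading out this relation gives (3).
\end{proof}

\section{Projective models of curves of genus $11$ with a $g^1_8$}\label{sModels}

Let $\cM\subseteq\cM_{11}$ be a dense open set of curves that have no automorphisms and satisfy the Gieseker--Petri theorem. For $C\in\cM$ the locus $W^2_8(C)$ is empty and $W^1_8(C)$ is a smooth connected threefold (see \cite[Chapter V]{ACGH}). If $A\in W^1_8(C)$, then $\omega_C\otimes A^{-1}$ is a complete $g^3_{12}$.

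Let $\cH$ be the variety of triples $(C,A,\iota)$, where $C\in\cM$, $A\in W^1_8(C)$ and $\iota$ is an isomorphism $|\omega_C\otimes A^{-1}|^\vee\to\bP^3$. It is a $\PGL_4$--torsor over the universal $W^1_8$, so $\cH\to\cM$ is smooth with irreducible fibres. If $C$ and a line bundle $A\in W^1_8(C)$ are defined over some field, then they lift to a point of $\cH$ over that field.

The triples for which $\omega_C\otimes A^{-1}$ is very ample form an open subset $\cH^\circ$ of the Hilbert scheme of curves of degree $12$ and genus $11$ in $\bP^3$. For such a curve $A=\omega_C(-1)$, and we have the multiplication maps
$$
\mu_k\colon H^0(C,A)\otimes H^0(\bP^3,\cO(k))\longrightarrow H^0(C,A(k)).
$$
The map $\mu_1$ is the Petri map, hence it is injective. We use the following maximal rank properties, which underlie the proof by Chang and Ran that $\cM_{11}$ is unirational (see \cite{CR}, and \cite{ACM} for a second proof).

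\begin{theorem}[Chang--Ran]\label{CRthm}
The set $\cH^\circ$ is not empty. For a general $C\in\cH^\circ$ one has $H^0(\cI_C(2))=H^1(\cI_C(5))=0$, and $\mu_3$ is surjective.
\end{theorem}

The next construction is also theirs. We go through it because we need the rational section.

\begin{proposition}\label{monad}
There are a rational variety $\cN$ and a dominant morphism $\cN\to\cH$ that has a rational section.
\end{proposition}

\begin{proof}
Consider monads on $\bP^3$ of the form
\begin{equation}\label{eMonad}
\cO(-1)^{\oplus3}\xrightarrow{\ \alpha\ }\cO^{\oplus10}\xrightarrow{\ \beta\ }\cO(1)^{\oplus4},
\end{equation}
where $\alpha$ is fibrewise injective, $\beta$ is surjective and $\beta\alpha=0$. The cohomology $E$ is a bundle of rank $3$. Let $\cN$ be the set of triples $(\alpha,\beta,\tau)$, with $\tau\colon\cO^{\oplus2}\to E(2)$, such that
\begin{enumerate}
\item[(a)] $H^0(\alpha^\vee(1))\colon\bC^{40}\to\bC^{30}$ is surjective, that is, $H^1(E^\vee(1))=0$;
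\item[(b)] $H^1(E(2))=0$;
\item[(c)] the degeneracy scheme of $\tau$ is a curve in $\cH^\circ$.
\end{enumerate}
The maps $\alpha$ satisfying (a) form an open subset of a vector space. The equation $\beta\alpha=0$ says that the rows of $\beta$ lie in the kernel of the map in (a). So the pairs $(\alpha,\beta)$ form an open subset of a vector bundle. The groups $H^2(E(2))$ and $H^3(E(2))$ vanish by \eqref{eMonad}, so the spaces $H^0(E(2))$ form a vector bundle where (b) holds. Condition (c) is open. Hence $\cN$ is rational or empty, and (c) defines a morphism $\cN\to\cH^\circ$.

It remains to lift the generic point of $\cH^\circ$. Let $C\subseteq\bP^3$ be the generic curve, defined over $\bC(\cH)$. Its pencil $A$ has no base points, because $\dim W^1_7(C)=1$. Since $\operatorname{Ext}^1(\cI_C(5),\cO)\cong H^0(A)$, Serre's construction gives a vector bundle $F$ and exact sequences
\begin{gather*}
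0\to H^0(A)^\vee\otimes\cO\xrightarrow{\ \tau\ } F\to\cI_C(5)\to0,\\
0\to\cO(-5)\to F^\vee\to H^0(A)\otimes\cO\to A\to0 .
\end{gather*}
Thus $H^1(F^\vee(k))=\coker\mu_k$ for all $k$, and $H^0(F^\vee(k))=\ker\mu_k$ for $k\le4$. For $E:=F(-2)$ we obtain
\begin{align*}
H^0(E(-1))&=H^0(\cI_C(2))=0, & H^1(E(-2))&=H^1(\cI_C(1))=0,\\
H^2(E(-2))^\vee&=\coker\mu_0=0, & H^3(E(-3))^\vee&=\ker\mu_1=0 .
\end{align*}
By Beilinson's theorem these four vanishings imply that $E$ is the cohomology of a linear monad, whose outer terms have ranks $h^2(E(-3))$ and $h^1(E(-1))$ (see \cite{Ja}). The monad is functorial in $E$, so it is defined over $\bC(\cH)$. The two ranks are $\dim\coker\mu_1=11-8=3$ and $h^1(\cI_C(2))=14-10=4$. Hence the monad has the shape \eqref{eMonad}.

Finally $H^1(E^\vee(1))=\coker\mu_3$ and $H^1(E(2))=H^1(\cI_C(5))$ vanish by Theorem \ref{CRthm}, and $\tau$ degenerates along $C$. This is the required point of $\cN$.
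\end{proof}

\begin{lemma}\label{odd}
The index of $\cH\to\cM$ is odd.
\end{lemma}

\begin{proof}
Let $C$ be the generic curve over $K=\bC(\cM)$. Choose a reduced canonical divisor defined over $K$. Its subdivisors of degree $4$ form a $K$--scheme of degree $\binom{20}{4}=4845$. So $C$ has an effective divisor $Z$ of degree $4$ over an extension $K'/K$ of odd degree.

In the symmetric product $C^{(8)}$, the locus $C^1_8$ of divisors moving in a pencil has dimension $4$. In the usual notation its cohomology class is $\theta^4/4!-x\theta^3/3!$, and $x^{8-k}\theta^k=11!/(11-k)!$ (see \cite[Chapters VII and VIII]{ACGH}). The subvariety $Z+C^{(4)}$ has class $x^4$. The refined intersection of the two is a zero--cycle on $C^1_8$, defined over $K'$, of degree
$$
\binom{11}{4}-\binom{11}{3}=165 .
$$
Hence $C^1_8$ has a point $D$ over an extension of $K$ of odd degree. The line bundle $\cO_C(D)$ gives a point of the generic fibre of $\cH\to\cM$ over that extension.
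\end{proof}

\section{The decomposition of the diagonal of $\cM_{11}$}\label{sDiagonal}

Let $\mathcal P$ be the moduli space of pairs $(S,C)$, where $S$ is a K3 surface and $C\subseteq S$ is a smooth curve of genus $11$ whose class is ample and primitive. By Mori and Mukai \cite{MM} and Mukai \cite{Mu3}, the forgetful map $\mathcal P\to\cM_{11}$ is birational. The general pair has no automorphisms. After shrinking $\cM$ we may therefore regard it as an open subset of $\mathcal P$ that carries a universal pair.

Let $\mathcal Q$ be the variety of triples $(S,C,C')$ such that $C'\in|C|$ and both $(S,C)$ and $(S,C')$ lie in $\cM$. Each of the two projections $\mathcal Q\to\cM$ makes $\mathcal Q$ an open subset of the projectivization of a vector bundle of rank $12$. Put
$$
\mathcal Y:=\{\ (S,C,C',A,\iota)\ \vert\ (S,C,C')\in\mathcal Q,\ (C',A,\iota)\in\cH\ \}.
$$
Projecting to $(C',A,\iota)$ shows that $\mathcal Y\approx\cH\times\bP^{11}$. We study the other projection
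$$
f\colon\mathcal Y\to\cM,\qquad (S,C,C',A,\iota)\mapsto C ,
$$
which is smooth with irreducible fibres.

Let $(S,C)$ be the generic pair, defined over $K=\bC(\cM)$, and put $H=\cO_S(C)$. Then $H^2=20$ and $\Pic(S_{\overline K})=\bZ H$. For $k=7,8$ let $M_k$ be the moduli space of stable sheaves on $S$ of rank $2$ with $c_1=H$ and $c_2=k$. Here semistability and slope stability coincide, so $M_k$ is a smooth projective $K$--variety of dimension $4k-26$. The surface $M_7$ is a K3 surface (see \cite{Mu1}). The sixfold $M_8$ is geometrically irreducible and deformation equivalent to the Hilbert scheme of three points on a K3 surface (see \cite{OG}, \cite{Yo}). Its Euler characteristic is thus $3200=2^7\cdot5^2$ (see \cite{Go}).

\begin{lemma}\label{sheaves}
Let $p$ be an odd prime. Every dense open subset of $M_8$ contains the class of a sheaf defined over $K_p$.
\end{lemma}

\begin{proof}
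The obstruction to representing a $K_p$--point of $M_k$ by a sheaf is a class in the Brauer group of $K_p$. Since the rank is $2$, twice this class is the obstruction for the determinant. The latter vanishes, because $H$ is defined over $K$. As the Brauer group of $K_p$ has no $2$--torsion, every $K_p$--point of $M_7$ or $M_8$ comes from a sheaf. By Section \ref{sIndex} it now suffices to show that $M_8(K_p)\neq\emptyset$.

If $p\ne5$, this holds because $\ind(M_8)$ divides $3200$. Let $p=5$. Both $S$ and $M_7$ have Euler characteristic $24$. So there are a point $x\in S$ and a sheaf $E'\in M_7$ defined over $K_5$. The kernel of a surjection $E'\to\cO_x$ is slope stable with $c_1=H$ and $c_2=8$. It gives a $K_5$--point of $M_8$.
\end{proof}

\begin{proposition}\label{one}
The morphism $f\colon\mathcal Y\to\cM$ has index $1$.
\end{proposition}

\begin{proof}
The generic fibre $\mathcal Y_K$ is a smooth variety. It parametrizes the triples $(C',A,\iota)$ with $C'$ in an open subset $U\subseteq|H|$ that contains the $K$--point $C$. Its fibre over this point is the generic fibre of $\cH\to\cM$. So $\ind(f)$ is odd by Lemma \ref{odd}. We must show that $\mathcal Y_K(K_p)\ne\emptyset$ for each odd prime $p$.

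We first work over $\overline K$. The pairs $(C',A)$ with $C'\in U$ and $A\in W^1_8(C')$ free of base points form a variety $W$ of dimension $11+3=14$. Following Lazarsfeld \cite{La}, attach to such a pair the dual $E$ of the kernel of $H^0(A)\otimes\cO_S\to A$. It is a bundle of rank $2$ with
$$
c_1(E)=H,\qquad c_2(E)=8,\qquad h^0(E)=6,\qquad h^1(E)=h^2(E)=0 .
$$
Putting $L=H^0(A)^\vee$, we have an exact sequence
\begin{equation}\label{eLM}
0\to L\otimes\cO_S\to E\to\omega_{C'}\otimes A^{-1}\to0 .
\end{equation}
The bundle $E$ is generically generated by its sections and $h^0(E^\vee)=0$. So every torsion free quotient of $E$ of rank $1$ has first Chern class $mH$ with $m\ge1$. Hence $E$ is stable.

By \eqref{eLM} the pair $(E,L)$ determines $(C',A)$. The pairs formed by a sheaf $E\in M_8$ with $h^0(E)=6$ and a two--dimensional subspace $L\subseteq H^0(E)$ form an irreducible variety of dimension $6+8=14$. Therefore $W$ dominates this variety. It follows that there is a dense open set $M^\circ\subseteq M_8$ such that, for each $E\in M^\circ$, a general pair $(E,L)$ comes from $W$. Intersecting $M^\circ$ with its Galois conjugates, we may assume that it is defined over $K$.

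By Lemma \ref{sheaves} some $E\in M^\circ$ is defined over $K_p$. We can choose a general $L\subseteq H^0(E)$ over the infinite field $K_p$. The cokernel of $L\otimes\cO_S\to E$ is then a line bundle $\omega_{C'}\otimes A^{-1}$ on a curve $C'\in U$, and both are defined over $K_p$. Choosing $\iota$ gives a $K_p$--point of $\mathcal Y_K$.
\end{proof}

\begin{theorem}\label{indexone}
There is a dominant rational map of index $1$ from a rational variety to $\cM_{11}$.
\end{theorem}

\begin{proof}
Take the composition $\cN\times\bP^{11}\to\cH\times\bP^{11}\approx\mathcal Y\to\cM$. Its index is $1$ by Propositions \ref{monad} and \ref{one} and Lemma \ref{index}(2).
\end{proof}

Together with Lemma \ref{index}(3), this proves Theorem \ref{main}(1). In Merkurjev's terminology \cite{Me}, it also shows that $\cM_{11}$ is $p$--retract rational for every prime $p$.

\section{The unirational parametrizations of $\cM_{11}$}\label{sParam}

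The closed points of the generic fibre in Theorem \ref{indexone} give multisections of coprime degrees, but these need not be rational. The following statement allows us to replace them by rational ones.

\begin{proposition}\label{cycles}
Let $Y$ be a smooth projective rational variety and $Y^\circ\subseteq Y$ a dense open set. Let $n\ge1$, and let $\Lambda\subseteq\CH_n(Y)$ be a finitely generated subgroup. Then there are classes $\beta_1,\dots,\beta_r\in\CH_n(Y)$ such that
\begin{enumerate}
\item the group they generate contains $\Lambda$;
\item for all integers $m_j\geq0$, not all zero, there is a rational map $\varphi\colon\bP^n\dashrightarrow Y^\circ$ with $[\varphi]=\sum m_j\beta_j$.
\end{enumerate}
\end{proposition}

For one--cycles, Tian and Zong \cite{TZ} proved generation by rational curves on every smooth projective rationally connected variety. The proof below uses an explicit version of the comb smoothing of Koll\'ar, Miyaoka and Mori (see \cite[II.7]{Ko}). The explicit formula has a rational parameter space, and this makes an induction on $n$ possible. We need some preparation.

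A \emph{chart} of a variety is an open subset isomorphic to an open subset of an affine space. For a single point, the next lemma is due to Gromov \cite{Gr} and to Bogomolov and B\"ohning \cite{BB}.

\begin{lemma}\label{charts}
Let $Y$ be obtained from $\bP^N$ by a sequence of blow--ups with smooth centres. Then every finite subset of $Y$ lies in a chart.
\end{lemma}

\begin{proof}
By induction it suffices to treat the blow--up of an open set $V\subseteq\bA^N$ along a smooth subvariety $Z$ of dimension $k\le N-2$. Let $\Sigma'$ be a finite subset of the blow--up and $\Sigma$ its image in $V$. A point of $\Sigma'$ lying over $z\in Z$ corresponds to a subspace $T'\supset T_zZ$ of dimension $k+1$.

Let $\overline Z$ be the closure of $Z$ in $\bA^N$, and let $\pi\colon\bA^N\to\bA^{k+1}$ be a general linear projection. Then $\pi$ is finite on $\overline Z$ and injective on each $T'$. Moreover, for $z\in\Sigma$, no point of $\overline Z\setminus\{z\}$ maps to $\pi(z)$. Hence $\pi|_{\overline Z}$ is a closed embedding over an affine neighbourhood $U$ of $\pi(\Sigma)$.

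In $\pi^{-1}(U)=U\times\bA^{N-k-1}$ the ideal of $\overline Z$ is therefore generated by functions $e$ and $y_i-\psi_i$, where $e,\psi_i\in\cO(U)$ and the $y_i$ are the fibre coordinates. The open subset of the blow--up on which $e$ generates this ideal is isomorphic to $U\times\bA^{N-k-1}$, with fibre coordinates $(y_i-\psi_i)/e$. It contains $\Sigma'$, since $e$ has no zeros on $\Sigma\setminus Z$ and $de$ is nonzero on each $T'$.
\end{proof}

\begin{lemma}\label{ruled}
Let $Y$ be as in Lemma \ref{charts} and let $n\ge1$. Then $\CH_n(Y)$ is generated by the classes $[\rho]$ of rational maps $\rho\colon B\times\bP^1\dashrightarrow Y$ with $\dim B=n-1$.
\end{lemma}

\begin{proof}
Let $Z\subseteq Y$ be a subvariety of dimension $n$ and $\widetilde Z$ a resolution. Choose a chart that meets $Z$, with coordinates in which it contains the origin. The formula $(z,s)\mapsto sz$ defines a rational map $\widetilde Z\times\bP^1\dashrightarrow Y$. Resolve it by blow--ups with smooth centres.

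The fibres over $s=1$ and $s=0$ are rationally equivalent. Their main components push forward to $[Z]$ and $0$. The other components are exceptional divisors, so each of them is birational to some $B\times\bP^1$.
\end{proof}

Now embed $Y$ in $\bP^m$. Let $h=(h_0,\dots,h_m)$ be forms of degree $a$ without common factor that define a birational map $\bP^N\dashrightarrow Y$. If $\Phi\in\bC(t)^{N+1}$ and $h(\Phi)\ne0$, then $h(\Phi)$ defines a morphism $\bP^1\to Y$. We denote by $\langle\Phi\rangle$ the one--cycle obtained by pushing forward $\bP^1$. Its degree is
$$
\deg\langle\Phi\rangle=-\sum_{p\in\bP^1}\ord_p h(\Phi),
$$
where the order of a vector is the least order of its entries. Limits of cycles are taken in the Chow variety $\Chow(Y)$ of effective one--cycles.

By a \emph{polar part} we mean a fraction $\eta=\phi/q$, not necessarily reduced, with the following properties. The numerator $\phi\in\bC[t]^{N+1}$ satisfies $h(\phi)\ne0$. The denominator $q\in\bC[t]$ is monic, $\deg q>\deg\phi$, and $q$ is divisible by
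$$
\delta:=\gcd\big(h_0(\phi),\dots,h_m(\phi)\big).
$$
The \emph{weight} of $\eta$ is $w(\eta):=a\deg q-\deg\delta$. Nonzero scalar multiples of $\eta$, and translates of $\eta$ in the variable $t$, are polar parts of the same weight.

\begin{lemma}\label{polar}
Let $o\in\bC^{N+1}$ satisfy $h(o)\ne0$.
\begin{enumerate}
\item If $\eta_1,\dots,\eta_k$ are polar parts with pairwise coprime denominators, then $\deg\langle o+\sum\eta_i\rangle\le\sum w(\eta_i)$.
\item Let $\eta=\phi/q$ be a polar part, $u$ the leading coefficient of $\phi$, and $b=\deg q-\deg\phi$. Assume that $h(xo+yu)\neq0$ for all $(x,y)\ne(0,0)$. Then $\deg\langle o+\epsilon\eta\rangle=w(\eta)$ for general $\epsilon\in\bC$, and
$$
\lim_{\epsilon\to\infty}\langle o+\epsilon\eta\rangle=\langle\phi\rangle+b\,\langle o+u/t\rangle .
$$
\item Let $\eta_1,\dots,\eta_k$ be polar parts with $\deg\langle o+\eta_i\rangle=w(\eta_i)$, and let $\theta_1,\dots,\theta_k\in\bC$ be distinct. Then
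$$
\lim_{s\to0}\Big\langle o+\sum_i\eta_i(t-\theta_i/s)\Big\rangle=\sum_i\langle o+\eta_i\rangle .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Phi=o+\sum\eta_i$. Near a root $p$ of $q_i$ we have $\Phi=(\phi_i+q_iv)/q_i$ with $v$ regular. Since $h(\phi_i+q_iv)\equiv h(\phi_i)$ modulo $q_i$, and $\delta_i$ divides $q_i$, we get $\ord_ph(\Phi)\ge\ord_p(\delta_i/q_i^a)$. At all other points, including $\infty$, the order is nonnegative. Summing over $p$ gives (1).

For (2) and (3) we use the following remark. Consider a family of maps $\bP^1\to Y$ depending rationally on $s$. Suppose that we have several coordinates on $\bP^1$, depending on $s$, such that the change between any two of them degenerates at $s=0$. Each coordinate gives a limit map. Then the limit cycle contains the sum of the cycles of these limit maps. Indeed, they correspond to distinct components of the special fibre of the closure of the graph in $\bA^1\times\prod\bP^1\times Y$. If the degree of this sum is at least the degree of the general member, then the two degrees agree and the sum is the whole limit.

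In (2) put $\epsilon=s^{-b}$. In the coordinate $t$ the limit map has cycle $\langle\phi\rangle$, of degree $a\deg\phi-\deg\delta=w(\eta)-ab$. In the coordinate $t'=st$ it has cycle $\langle o+u/t'^{\,b}\rangle=b\langle o+u/t\rangle$, of degree $ab$. We conclude by (1).

In (3) use the coordinates $t-\theta_i/s$. Polar parts vanish at infinity, so the limit maps have cycles $\langle o+\eta_i\rangle$. We conclude again by (1).
\end{proof}

We finally recall how a family of curves acts on cycles (see \cite[Chapters 10 and 16]{Fu} and \cite[I.3]{Ko}). Let $W$ be a projective variety of dimension $n-1$. A rational map $c\colon W\dashrightarrow\Chow(Y)$ determines an $n$--cycle on $W\times Y$ whose components dominate $W$ and whose general fibres are the cycles $c(w)$. Let $\sigma(c)\in\CH_n(Y)$ be its push--forward. The class $\sigma(c)$ does not depend on the birational model of $W$, and it is additive in $c$. It vanishes if $c$ is constant and $n\ge2$.

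If $T$ is smooth and projective and $c\colon T\to\Chow(Y)$ is a morphism, the associated correspondence has fibres of dimension at most one over $T$. It induces a homomorphism $c_\#\colon\CH_{n-1}(T)\to\CH_n(Y)$ such that
\begin{equation}\label{eSweep}
c_\#[\psi]=\sigma(c\circ\psi)\qquad\text{for every }\psi\colon W\dashrightarrow T .
\end{equation}

\begin{proof}[Proof of Proposition \ref{cycles}]
We argue by induction on $n$, for all $Y$ at once. We may assume that $N:=\dim Y\ge n$.

\emph{Step 1. Choice of generators.} Resolve a birational map $\bP^N\dashrightarrow Y$ and lift $\Lambda$ by Lemma \ref{index}(1). We may thus assume that $Y$ is as in Lemma \ref{charts}. By Lemma \ref{ruled}, $\Lambda$ is contained in the span of finitely many classes $[\rho_j]$, with $\rho_j\colon B_j\times\bP^1\dashrightarrow Y$.

Choose a chart that meets the images of all the $\rho_j$, and let $h\colon\bP^N\dashrightarrow Y$ be the corresponding birational map. Then $\rho_j$ is given by $h(\phi_j)\ne0$ for some $\phi_j\in\bC(B_j)[t]^{N+1}$. After a general change of coordinate on $\bP^1$, the leading coefficient $u_j$ of $\phi_j$ satisfies $h(u_j)\ne0$. We add the constant polynomials $u_j$ to the list of the $\phi_j$. The corresponding new maps $\rho_j$ have class zero.

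For each member of the enlarged list let $\delta_j$ be the monic greatest common divisor of the entries of $h(\phi_j)$. Put
$$
\eta_j=\frac{\phi_j}{t^{\deg\phi_j+1}\,\delta_j},\qquad b_j=\deg\delta_j+1 .
$$
The specialization $\eta_{j,y}$ at a general point $y\in B_j$ is a polar part.

Fix a general $o\in\bC^{N+1}$, so that $h(o)$ defines a point of $Y^\circ$. The base locus of $h$ has codimension at least $2$. Hence it misses the line joining $o$ to $u_j(y)$ for general $y$, and Lemma \ref{polar}(2) applies to $\eta_{j,y}$. Let $\lambda_j\colon B_j\times\bP^1\dashrightarrow Y$ be given by $h(o+u_j/t)$, and put
$$
\gamma_j=[\rho_j]+b_j[\lambda_j].
$$
For the member added to the list on account of $\phi_j$, this class is $[\lambda_j]$. So the group generated by all the $\gamma_j$ contains $\Lambda$.

\emph{Step 2. The case $n=1$.} Here each $B_j$ is a point, and we take $\beta_j=\gamma_j$. The members of a family of cycles over $\bP^1$ are rationally equivalent. By Lemma \ref{polar}(2), $\gamma_j$ is therefore the class of $\langle o+\epsilon_j\eta_j\rangle$ for general $\epsilon_j$. Apply Lemma \ref{polar}(3) to the list in which $\epsilon_j\eta_j$ is repeated $m_j$ times. We obtain a map $\bP^1\to Y$ of class $\sum m_j\gamma_j$ that sends $\infty$ to $h(o)\in Y^\circ$.

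\emph{Step 3. The inductive step.} Let $n\ge2$. For each $j$ choose a generically finite dominant map $\pi_j\colon B_j\dashrightarrow\bA^{n-1}$. Choose also a nonconstant $\theta_j\in\bC(B_j)$ that separates the points of its general fibre. Introduce independent parameters $x_j\in\bA^{n-1}$, $\epsilon_j\in\bA^1$ and $s\in\bA^1$, and put
$$
\Phi=o+\sum_j\epsilon_j\sum_{y\in\pi_j^{-1}(x_j)}\eta_{j,y}\big(t-\theta_j(y)/s\big).
$$
The inner sums are traces, so $\Phi$ is a rational function of $t$ and of the parameters. On a dense open subset $T^\circ$ of the affine space of parameters, $h(\Phi)$ defines a morphism
$$
e\colon T^\circ\times\bP^1\to Y,\qquad e(T^\circ\times\{\infty\})=\{h(o)\}.
$$
Let $T\supseteq T^\circ$ be a smooth projective compactification on which $\langle\Phi\rangle$ extends to a morphism $c\colon T\to\Chow(Y)$. The variety $T$ is rational.

We claim that each $\gamma_j$ lies in the image of $c_\#$. Give general constant values to the $x_i$ and $\epsilon_i$ with $i\ne j$. We obtain a rational map to $T^\circ$ in the variables $(x_j,\epsilon_j,s)$. Since $T$ is projective, this map can be restricted first to the divisor $s=0$ and then to the divisor $\epsilon_j=\infty$. Let $\psi_j\colon\bA^{n-1}\dashrightarrow T$ be the result. By parts (3) and (2) of Lemma \ref{polar}, for general $x$ we have
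$$
c(\psi_j(x))=D_j+\sum_{y\in\pi_j^{-1}(x)}\Big(\langle\phi_{j,y}\rangle+b_j\langle o+u_j(y)/t\rangle\Big),
$$
where $D_j$ does not depend on $x$. Formula \eqref{eSweep} gives $c_\#[\psi_j]=\gamma_j$, as claimed.

Apply the inductive hypothesis to $T$, $T^\circ$ and the subgroup of $\CH_{n-1}(T)$ generated by the $[\psi_j]$. Let $\beta'_1,\dots,\beta'_r$ be the resulting classes, and put $\beta_k=c_\#\beta'_k$. The span of the $\beta_k$ contains all the $\gamma_j$, which proves (1). If the $m_k\geq0$ are not all zero, then $\sum m_k\beta_k'=[\psi]$ for some $\psi\colon\bP^{n-1}\dashrightarrow T^\circ$. By \eqref{eSweep}, $\sum m_k\beta_k$ is the class of
$$
e\circ(\psi\times\mathrm{id})\colon\bP^{n-1}\times\bP^1\dashrightarrow Y .
$$
The source is rational and the image meets $Y^\circ$, which proves (2).
\end{proof}

\begin{corollary}\label{degrees}
Let $X$ be a smooth projective variety of positive dimension. Assume that a rational variety dominates $X$ by a map of index $i$. Then every sufficiently large multiple of $i$ is the degree of a unirational parametrization of $X$. If $i=1$ and $n<\dim X$, then $\CH_n(X)$ is generated by classes of rational subvarieties.
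\end{corollary}

\begin{proof}
We may assume that the map is a morphism $f\colon Y\to X$ with $Y$ smooth and projective. Choose $z\in\CH_{\dim X}(Y)$ with $f_*z=i[X]$, and apply Proposition \ref{cycles} to $\Lambda=\bZ z$. Write $f_*\beta_j=d_j[X]$. The $d_j$ are nonnegative, and their greatest common divisor is $i$. So every large multiple of $i$ has the form $\sum m_jd_j$ with $m_j\ge0$. It is the degree of the corresponding map $f\circ\varphi$.

Now let $i=1$ and $0<n<\dim X$; the case $n=0$ is trivial. Let $X'$ be the blow--up of $X$ at two points, with exceptional divisors $E_1$, $E_2$. Intersection with $(-E_1)^n$ and $(-E_2)^n$ defines a homomorphism $\alpha\colon\CH_n(X')\to\bZ^2$. It sends the classes of linear spaces $\bP^n\subseteq E_1$ and $\bP^n\subseteq E_2$ to a basis.

Fix $z\in\CH_n(X')$. We may assume that $f$ factors through $X'$. By Lemma \ref{index}(1) and Proposition \ref{cycles}, there are classes $\beta_j\in\CH_n(X')$ with two properties. They span a group $G$ with $z\in G$ and $\alpha(G)=\bZ^2$. Their positive combinations are classes of maps $\bP^n\dashrightarrow X'\setminus(E_1\cup E_2)$.

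Put $\beta=\sum\beta_j$, and choose a surjection $\ell\colon\bZ^2\to\bZ$ with $\ell\alpha(\beta)=0$. The elements $\xi\in G$ with $\ell\alpha(\xi)=1$ generate $G$. For such a $\xi$ and all large $k$, the class $\xi+k\beta$ is a positive combination of the $\beta_j$, so it equals some $[\varphi]$. It is indivisible, because $\ell\alpha$ takes the value $1$ on it. Hence $\varphi$ is birational onto its image. The identity
$$
\xi=(k+1)(\xi+k\beta)-k\big(\xi+(k+1)\beta\big)
$$
now expresses $z$ through rational subvarieties not contained in $E_1\cup E_2$. Pushing forward to $X$ completes the proof.
\end{proof}

Theorem \ref{indexone} and Corollary \ref{degrees} give parts (2) and (3) of Theorem \ref{main}.

\section{A parametrization of odd degree of $\cM_{14}$}\label{s14}

Let $\Pic^d_8$ be the universal Picard variety of degree $d$ over $\cM_8$.

\begin{lemma}\label{pic}
There is a dominant rational map of odd index from a rational variety $R$ to $\Pic^8_8$.
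\end{lemma}

\begin{proof}
Put $\mathbf G=G(2,6)\subseteq\bP^{14}$. By Mukai \cite{Mu2}, a general curve of genus $8$ is the section of $\mathbf G$ by a $\bP^7$, which is unique up to the action of $\PGL_6$. Eight general points of $\mathbf G$ span such a $\bP^7$, and they form a general divisor of degree $8$ on the curve. Hence
$$
\Pic^8_8\approx\Sym^8\mathbf G/\PGL_6 ,
$$
and the action is generically free.

Let $\Gamma=\PGL_2\subseteq\PGL_6$ act through the first factor of $\bC^6=\bC^2\otimes\bC^3$. The generic $\PGL_6$--torsor corresponds to a central simple algebra of degree $6$ over $K=\bC(\Pic^8_8)$. Over $K_2$ this becomes the algebra of $3\times3$ matrices over a quaternion algebra, so the torsor reduces to $\Gamma$. Therefore the map $\Sym^8\mathbf G/\Gamma\dashrightarrow\Pic^8_8$ has odd index.

Let $V$ be the sum of two copies of the adjoint representation of $\Gamma$. It is generically free, and $V/\Gamma\approx\bA^3$. Put $R=(\Sym^8\mathbf G\times V)/\Gamma$. By the no--name lemma $R\approx(\Sym^8\mathbf G/\Gamma)\times\bA^6$, so $R\dashrightarrow\Pic^8_8$ has odd index.

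The Grassmannian $\mathbf G$ contains the linear representation $\operatorname{Hom}(\bC^2,\bC^2\oplus\bC^2)$ of $\Gamma$ as an invariant open subset. By the no--name lemma again, the generic fibre of $R\dashrightarrow V/\Gamma$ is birational to $\Sym^8\bA^8$. This variety is rational by \cite{Ma}. Hence $R$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main14}]
Let $\mathcal W$ be the moduli space of pairs $(C,A)$, where $C$ is a general curve of genus $14$ and $A\in W^1_8(C)$. By Castelnuovo's formula, $\mathcal W\to\cM_{14}$ has degree $429$.

We use Verra's theorem (see \cite{Ve} and \cite[Section 4]{Sc}). For a general pair, $|\omega_C\otimes A^{-1}|$ embeds $C$ in $\bP^6$. The curve lies on exactly five independent quadrics, and these link it to a smooth curve $B$ of genus $8$ and degree $14$. Conversely, the curve $B\subseteq\bP^6$ defined by a general point of $\Pic^{14}_8$ lies on exactly seven independent quadrics. A general five--dimensional space of them links $B$ to such a curve $C$. The two constructions are inverse to each other. Thus $\mathcal W$ is birational to a possibly twisted $G(5,7)$--bundle over $\Pic^{14}_8$.

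A general point of $\Pic^8_8$ is a curve $B$ with a unique effective divisor $D$ of degree $8$. The map
$$
\Pic^8_8\dashrightarrow\Pic^{14}_8,\qquad (B,D)\mapsto\big(B,\cO_B(7D)\otimes\omega_B^{-3}\big)
$$
has degree $7^{16}$. Composing it with the map of Lemma \ref{pic}, we obtain a map $R\dashrightarrow\Pic^{14}_8$ of odd index.

The line bundle $\cO_B(7D)\otimes\omega_B^{-3}$ is defined over $\bC(R)$. So the pull--back of the Grassmann bundle to $R$ is birational to $R\times G(5,7)$, which is rational. Its map to $\mathcal W$ has odd index, being a base change of a map of odd index. By Lemma \ref{index}(2), so does its map to $\cM_{14}$. The theorem now follows from Corollary \ref{degrees} and Lemma \ref{index}(3).
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[ACM]{ACM} C. Anghel, I. Coand\u a, N. Manolache, \emph{On the vector bundles from Chang and Ran's proof of the unirationality of $\cM_g$, $g\le13$}, arXiv:1711.06060.

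\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem[BB]{BB} F. Bogomolov, Ch. B\"ohning, \emph{On uniformly rational varieties}, Amer. Math. Soc. Transl. Ser. 2, 234 (2014), 33--48.

\bibitem[BBC]{BBC} Ch. B\"ohning, H.-Chr. Graf von Bothmer, G. Casnati, \emph{Birational properties of some moduli spaces related to tetragonal curves of genus $7$}, arXiv:1105.0310.

\bibitem[CR]{CR} M.-C. Chang, Z. Ran, \emph{Unirationality of the moduli spaces of curves of genus $11$, $13$ (and $12$)}, Invent. Math. 76 (1984), 41--54.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GLL]{GLL} O. Gabber, Q. Liu, D. Lorenzini, \emph{The index of an algebraic variety}, Invent. Math. 192 (2013), 567--626.

\bibitem[Go]{Go} L. G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. 286 (1990), 193--207.

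\bibitem[Gr]{Gr} M. Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. 2 (1989), 851--897.

\bibitem[Ja]{Ja} M. Jardim, \emph{Instanton sheaves on complex projective spaces}, Collect. Math. 57 (2006), 69--91.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[La]{La} R. Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986), 299--307.

\bibitem[Ma]{Ma} A. Mattuck, \emph{The field of multisymmetric functions}, Proc. Amer. Math. Soc. 19 (1968), 764--765.

\bibitem[Me]{Me} A. Merkurjev, \emph{Versal torsors and retracts}, Transform. Groups 25 (2020), 843--858.

\bibitem[MM]{MM} S. Mori, S. Mukai, \emph{The uniruledness of the moduli space of curves of genus $11$}, Lecture Notes in Math. 1016, Springer, 1983, 334--353.

\bibitem[Mu1]{Mu1} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces, I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata Institute, 1987, 341--413.

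\bibitem[Mu2]{Mu2} S. Mukai, \emph{Curves and Grassmannians}, in: Algebraic geometry and related topics (Inchon, 1992), International Press, 1993, 19--40.

\bibitem[Mu3]{Mu3} S. Mukai, \emph{Curves and K3 surfaces of genus eleven}, in: Moduli of vector bundles, Dekker, 1996, 189--197.

\bibitem[OG]{OG} K. O'Grady, \emph{The weight--two Hodge structure of moduli spaces of sheaves on a K3 surface}, J. Algebraic Geom. 6 (1997), 599--644.

\bibitem[RO]{RO} \'A. D. R\'ios Ortiz, \emph{The moduli of curves is stably rational for $g\le10$}, arXiv:2612.18104.

\bibitem[SA]{SA} \emph{Stably $\bA^1$--connected varieties that are not $\bA^1$--connected}, preprint, arXiv:2612.25123.

\bibitem[Sc]{Sc} F.-O. Schreyer, \emph{Computer aided unirationality proofs of moduli spaces}, arXiv:1109.4600.

\bibitem[Se]{Se} E. Sernesi, \emph{L'unirazionalit\`a della variet\`a dei moduli delle curve di genere dodici}, Ann. Scuola Norm. Sup. Pisa 8 (1981), 405--439.

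\bibitem[TZ]{TZ} Z. Tian, H. R. Zong, \emph{One--cycles on rationally connected varieties}, Compos. Math. 150 (2014), 396--408.

\bibitem[Ve]{Ve} A. Verra, \emph{The unirationality of the moduli spaces of curves of genus $14$ or lower}, Compos. Math. 141 (2005), 1425--1444.

\bibitem[Vo]{Vo} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. 201 (2015), 207--237.

\bibitem[YYZ]{YYZ} S. Yang, X. Yu, Z. Zhu, \emph{Nonrational varieties with unirational parametrizations of coprime degrees}, arXiv:2508.03623.

\bibitem[Yo]{Yo} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001), 817--884.

\end{thebibliography}

\end{document}
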